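\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\Lo}{\mathrm{Lo}}
\newcommand{\Mid}{\mathrm{Mid}}
\newcommand{\Hi}{\mathrm{Hi}}

\begin{document}

\title{Optimal Comparator Networks for Exact and Approximate Selection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines the leading constant in the size of selection networks of small depth.

\smallskip

A selection network is a fixed sequence of compare-and-swap operations that separates the $t$ largest of $n$ inputs from the others. Alekseev proved in 1969 that $(n-t)\log_2(t+1)$ comparators are necessary, and Yao found the exact asymptotics for fixed $t$. For the median, $t=n/2$, the lower bound is $\frac12 n\log_2 n$, while the best construction, due to Jimbo and Maruoka, uses about $1.893\,n\log_2 n$ comparators.

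\smallskip

We construct networks of polylogarithmic depth with $n\log_2 t+O(n(\log\log t)^2)$ comparators for every $4\le t\le n/2$. Alekseev's bound is therefore asymptotically tight whenever $t\to\infty$ and $t=o(n)$. For the median we obtain size $(1+o(1))\,n\log_2 n$ and depth $O(\log n)$, and we prove a matching lower bound on the size of all networks of depth $n^{o(1)}$. We also give matching bounds for shallow networks that may misplace an $\eps$ fraction of the inputs. The construction adapts the tournaments that Haeupler, Mohapatra and Su used to compute quantiles by gossip.
\end{abstract}

\section{Introduction}

In hardware, in secure computation and in encodings of cardinality constraints, the comparisons that an algorithm makes often have to be fixed before the data is seen. Comparator networks are the classical model for such algorithms, and their three basic tasks are merging, selection and sorting~\cite[Section 5.3.4]{Knuth}. The number of comparators needed for merging is known up to lower-order terms~\cite{MPT96}. For selection it has been known only up to a constant factor.

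\smallskip

A \textbf{comparator network} has $n$ wires, each carrying one value. A comparator acts on two wires, placing the larger value on a specified one of them and the smaller value on the other. The \textbf{size} of a network is its number of comparators. Its \textbf{depth} is the number of layers needed to run it, where comparators in the same layer use disjoint wires. All logarithms are to base $2$.

\smallskip

A network with $t$ designated \emph{top} wires is an \textbf{$(n,t)$-selector} if the $t$ largest inputs always end on the top wires. The other wires are the \emph{bottom} wires. The network is an \textbf{$\eps$-approximate $(n,t)$-selector} if, on every input, fewer than $\eps n$ of the $t$ largest values end on bottom wires. Exact selection is the case $\eps=1/n$. By symmetry it is enough to consider $t\le n/2$.

\smallskip

Alekseev~\cite{Ale69} proved that an $(n,t)$-selector has size at least $(n-t)\lceil\log(t+1)\rceil$. Yao~\cite{Yao80} showed that this is correct up to $o(n)$ for fixed $t$. For $t=n/2$, Pippenger~\cite{Pip91} gave networks of size $(2+o(1))\,n\log n$, four times the lower bound. Jimbo and Maruoka~\cite{JM96} replaced $2$ by any constant above $3/\log 3=1.8927\ldots$, with depth $O(\log n)$. We know of no later improvement on either side.

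\smallskip

Our main result lowers the constant to $1$ for all $t$ at once.

\begin{theorem}\label{thm:exact}
For all $4\le t\le n/2$ there is an $(n,t)$-selector of size $n\log t+O(n(\log\log t)^2)$ and depth $O(\log t\cdot\log(2n/t))$.
\end{theorem}

We derive it from a construction for approximate selection, whose cost per wire depends only on the accuracy.

\begin{theorem}\label{thm:approx}
For all $0\le t\le n$ and $1/n\le\eps\le1/4$ there is an $\eps$-approximate $(n,t)$-selector of size $n\log\frac1\eps+O(n(\log\log\frac1\eps)^2)$ and depth $O(\log\frac1\eps)$.
\end{theorem}

Alekseev's bound charges only the $n-t$ bottom wires, which for the median accounts for half of our upper bound. We show that in a shallow network the top wires can be charged as well.

\begin{theorem}\label{thm:lower}
Let $1\le t\le n/2$ and $1/n\le\eps\le1/4$. Every $\eps$-approximate $(n,t)$-selector of depth at most $d$, where $d\ge1$, has size at least
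\[
n\log\frac{\min(t/n,\,1/d)}{\eps}-5n .
\]
In particular, an $(n,t)$-selector of depth $d$ has size at least $n\log\min(t,n/d)-5n$.
\end{theorem}

Together these theorems give the following asymptotics.

\begin{corollary}\label{cor:tight}
Let $t\le n/2$ and $t\to\infty$.
\begin{enumerate}
\item If $t=o(n)$, the smallest $(n,t)$-selector has size $(1+o(1))\,n\log t$.
\item For every such $t$, the size $(1+o(1))\,n\log t$ is achieved in depth $O(\log^2n)$ and is optimal among selectors of depth $n^{o(1)}$.
\item If $t=\Theta(n)$, $\eps\ge1/n$ and $\eps\to0$, the size $(1+o(1))\,n\log\frac1\eps$ is achieved in depth $O(\log\frac1\eps)$ and is optimal among $\eps$-approximate selectors of depth $(1/\eps)^{o(1)}$.
\end{enumerate}
\end{corollary}

One case is not settled here, namely $t=\Theta(n)$ with no restriction on the depth. For the median the constant then lies between $1/2$ and $1$. By Theorem~\ref{thm:lower}, a network achieving a constant $1-\gamma$ would need depth $\Omega(n^{\gamma})$. We also note that our networks are obtained by the probabilistic method and that the lower-order terms have large constants.

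\paragraph{Technical Summary.}
Our starting point is the gossip algorithm of Haeupler, Mohapatra and Su~\cite{HMS18}, from which we take two ideas. The first is the $2$-tournament: if every node keeps the smaller of two random values, the fraction of large values is squared. The second is to reach an exact answer through an approximate one, by throwing away the values that are known to lie outside a narrow window around the target and continuing with the rest.

\smallskip

Mark the $t$ largest inputs by ones and the others by zeros. We first split the wires roughly, so that the low part contains few ones and the high part contains few zeros. This costs only $O(\log\log t)$ comparators per wire. The expensive step is to find wires in the low part that can be thrown away, that is, wires that carry a zero on \emph{every} input. For this we play $2$-tournaments. Each wire has a score, wires of equal score are paired at random, and the wire that receives the minimum gains a point. A wire with $L$ points is discarded. The size is the sum of the scores, so everything depends on how small $L$ can be.

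\smallskip

In gossip the random choices are made after the input. In a network the input may depend on the wiring, and squaring fails: $2^j$ well-placed ones suffice to put a one on a wire of score $j$. The most one can hope for is that each point halves the number of ones. Even this cannot be proved one score at a time, because a tournament among ones alone passes almost all of them on to the next score.

\smallskip

We show that halving holds in an amortized sense. Suppose that the low part has $N$ wires and that $a_j$ ones reach score $j$. A one gains a point only by meeting another one. Naming the positions of the $a_j$ ones takes about $a_j\log(N/a_j)$ bits, and each later meeting is a coincidence worth about $\log(N/a_j)$ bits. Hence no choice of positions causes much more than $a_j$ meetings at \emph{all later scores together}:
\[
a_{j+1}+a_{j+2}+\cdots\le(1+o(1))\,a_j .
\]
This says that the tail sums of the sequence halve at each step, and so $L=(1+o(1))\log t$ is enough.

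\smallskip

For the lower bound we run Alekseev's argument twice. Starting from an input with $t-m$ ones, it counts comparators that see two zeros. Starting from a larger input with $t+m$ ones, it counts comparators that see two ones. The two runs differ on only $2m$ wires at any time, so at most $m$ comparators per layer are counted twice.

\paragraph{Related Work.}
Our scores are the labels from Alekseev's lower bound~\cite{Ale69}, used as a rule for building the network. Yao's recursive construction~\cite{Yao80} also sends the smaller and the larger outputs of a layer of comparators to separate subproblems, and uses that at most half of the ones lie on the smaller outputs. It treats each subproblem in isolation, which becomes wasteful when $t$ is close to $n$. The plan of classifying approximately and then correcting the errors with expanding graphs is that of Pippenger~\cite{Pip91} and of Jimbo and Maruoka~\cite{JM96}. Union bounds over small sets in random graphs go back to Pinsker~\cite{Pin73}. What is new in our analysis is that one set of ones pays for its collisions at all later scores.

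The sorting networks of Ajtai, Koml\'os and Szemer\'edi~\cite{AKS83} have depth $O(\log n)$, and we use them as a black box in the parts of the construction that contribute only lower-order terms to the size. Our first phase consists of two layers of small sorters with a random rearrangement in between. Devices of this kind appear in~\cite{AKS92,Chv92}; see~\cite{DKP22} for recent work on networks built from larger sorters. Lower bounds on the constants for sorting networks are proved in~\cite{KLMPSS95}.

Selection is much cheaper when the worst case or the fixed wiring is given up. Leighton, Ma and Suel~\cite{LMS97} showed that $\Theta(n\log\log n)$ comparators are necessary and sufficient to find the median of a random permutation with high probability, and adaptive algorithms need only $O(n)$ comparisons~\cite{BFPRT73}.

\section{The Tournament Networks}\label{sec:approx}

This section proves Theorem~\ref{thm:approx}. By Lemma~\ref{lem:basic}, we may assume that the input consists of $t$ ones and $n-t$ zeros. The \emph{error} of a network on such an input is the number of ones that end on bottom wires. It equals the number of zeros that end on top wires. We write $a\pm b$ for the interval $[a-b,a+b]$.

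The network has two phases. The first makes the misplaced values sparse, at a small cost. The second collects almost all of them in a small set of wires and accounts for the leading term of the size.

\subsection{Phase I: Making the Misplaced Values Sparse}

Let $0<\delta\le1/2$. Put $\gamma=\delta/8$, $M=\lceil\gamma^{-4}\rceil$ and $p=t/n$. Algorithm~\ref{alg:split} divides the wires into three sets $\Lo$, $\Mid$ and $\Hi$. All sorting is done with the networks of Lemma~\ref{lem:aks}.

\begin{algorithm}[H]
\caption{\texttt{ROUGH-SPLIT}$(n,t,\delta)$}\label{alg:split}
\begin{algorithmic}[1]
\STATE If $n<M/\gamma$, sort all wires, let $\Hi$ be the $t$ highest and $\Lo$ the others, and stop.
\STATE Write $n=bM+r$ with $0\le r<M$, and put $r$ wires aside.
\STATE Divide the other wires into $b$ blocks of size $M$ and sort each block.\label{line:first}
\STATE Divide the same wires into $b$ blocks of size $M$ uniformly at random and sort each block.\label{line:second}
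\STATE From each of these blocks, put the highest $\max(0,\lfloor(p-3\gamma)M\rfloor)$ wires in $\Hi$ and the lowest $\max(0,\lfloor(1-p-3\gamma)M\rfloor)$ wires in $\Lo$.
\STATE Put all remaining wires in $\Mid$.
\end{algorithmic}
\end{algorithm}

The purpose of Line~\ref{line:first} is to leave so few possible states that a single random partition works for all of them.

\begin{lemma}\label{lem:balanced}
The partition in Line~\ref{line:second} can be chosen so that the following holds for every input. If a fraction $p_0$ of the $bM$ wires carry ones, then at most $\gamma b$ blocks of the partition contain a number of ones outside $(p_0\pm\gamma)M$.
\end{lemma}

\begin{proof}
After Line~\ref{line:first} the $bM$ wires are in one of at most $(M+1)^b$ states. Fix a state. If more than $\gamma b$ blocks deviate, then some $q=\lceil\gamma b/2\rceil$ blocks deviate in the same direction. The union of $q$ given blocks is a uniformly random set of $qM$ wires. By Lemma~\ref{lem:hoeffding}, its fraction of ones deviates from $p_0$ by more than $\gamma$ in a given direction with probability at most
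\[
\exp(-2\gamma^2qM)\le\exp(-\gamma^3bM)\le\exp(-b/\gamma).
\]
Summing over the states, the sets of blocks and the two directions bounds the failure probability by $\bigl(4(M+1)\exp(-1/\gamma)\bigr)^b$. This is less than $1$, since $4(\gamma^{-4}+2)<\exp(1/\gamma)$ for $\gamma\le1/16$.
\end{proof}

\begin{lemma}\label{lem:split}
For $0\le t\le n$ and $0<\delta\le1/2$, Algorithm~\ref{alg:split} gives a network of size $O(n\log\frac1\delta)$ and depth $O(\log\frac1\delta)$ with
\[
|\Lo|\le n-t,\qquad|\Hi|\le t,\qquad|\Mid|\le\delta n .
\]
Every input with $t$ ones leaves at most $\delta n$ ones on $\Lo$ and at most $\delta n$ zeros on $\Hi$.
\end{lemma}

\begin{proof}
Every sorter has at most $M/\gamma=(1/\delta)^{O(1)}$ wires, which gives the size and the depth. If $n<M/\gamma$, the other claims are immediate. So assume $n\ge M/\gamma$, and hence $r\le\gamma n$.

We have $|\Hi|\le pbM\le t$ and $|\Lo|\le(1-p)bM\le n-t$. Each block contributes at most $6\gamma M+2\le7\gamma M$ wires to $\Mid$. Thus $|\Mid|\le7\gamma n+r\le\delta n$.

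The $bM$ wires carry between $t-r$ and $t$ ones, so $|p_0-p|\le r/(bM)\le2\gamma$. By Lemma~\ref{lem:balanced}, in all but $\gamma b$ blocks the number of ones lies in $(p\pm3\gamma)M$. Once such a block is sorted, it has only ones in $\Hi$ and only zeros in $\Lo$. The exceptional blocks contain at most $\gamma bM\le\delta n$ wires.
\end{proof}

Phase I alone is already an approximate selector, though with an unspecified constant in its size.

\begin{corollary}\label{cor:rough}
For $0\le t\le n$ and $0<\delta\le1/2$ there is a network with $t$ top wires, size $O(n\log\frac1\delta)$ and depth $O(\log\frac1\delta)$ whose error is always at most $2\delta n$.
\end{corollary}

\begin{proof}
As top wires take $\Hi$ together with $t-|\Hi|$ wires of $\Mid$. There are enough of these because $|\Lo|\le n-t$. A misplaced one lies on $\Lo$ or on $\Mid$.
\end{proof}

\subsection{Phase II: Collecting the Misplaced Values}

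We now consider $N$ wires that carry few ones. Let $\ell$ be a real number that is at least a sufficiently large absolute constant $\ell_0$, and set
\[
L=\lceil\ell+40\log^2\ell\rceil,\qquad g=7\log L,\qquad P=N/L^5 .
\]
We assume $N\ge L^{14}$. Algorithm~\ref{alg:tournament} declares each wire either \emph{discarded} or \emph{kept}. Until then the wire is \emph{active}. Scores belong to wires, not to values, so they are determined when the network is built.

\begin{algorithm}[H]
\caption{\texttt{SCORED-TOURNAMENT}$(N,\ell)$}\label{alg:tournament}
\begin{algorithmic}[1]
\STATE Make every wire active, with score $0$.
\FOR{each of $8L$ rounds}
  \FOR{$j=0,\dots,L-1$ in parallel}
    \STATE Let $C$ be the \emph{class} of active wires with score $j$ at the start of the round.
    \STATE If $|C|<P$, keep all of $C$. Otherwise, if $|C|$ is odd, keep one wire of $C$.\label{line:keep}
    \STATE Pair the wires of $C$ that are still active uniformly at random, and put a comparator on each pair.
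    \STATE In each pair, raise the score of the wire that receives the minimum by $1$.
  \ENDFOR
  \STATE Discard the wires of score $L$.
\ENDFOR
\STATE Keep all wires that are still active.\label{line:end}
\end{algorithmic}
\end{algorithm}

The cost of the network and the number of kept wires are bounded regardless of the random choices.

\begin{lemma}\label{lem:cost}
Algorithm~\ref{alg:tournament} gives a network of size at most $NL$ and depth at most $8L$. At most $N/L^2$ wires are kept.
\end{lemma}

\begin{proof}
Each comparator raises one score by $1$, and no score exceeds $L$. Each round is one layer.

Line~\ref{line:keep} is executed at most $8L^2$ times and keeps at most $P$ wires each time, for a total of at most $8N/L^3$. For Line~\ref{line:end}, consider the sum of $2^{-\text{score}}$ over the active wires. It starts at $N$. In each round every active wire either leaves or is paired, and a pair of score $j$ turns $2\cdot2^{-j}$ into at most $\frac32\cdot2^{-j}$. The final sum is therefore at most $N(3/4)^{8L}$. An active wire contributes more than $2^{-L}$, so at most $N(2(3/4)^8)^L\le N4^{-L}$ wires remain. Finally, $8/L^3+4^{-L}\le1/L^2$.
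\end{proof}

For the union bound below we need names for places in the network that do not depend on the random choices. The sizes of all classes are deterministic. List the class of score $j$ in a round as follows: first the maximum outputs of the previous round's comparators at score $j$, then the minimum outputs of the previous round's comparators at score $j-1$, each in the order of the comparators. In the first round use the order of the inputs. If one wire has to be kept for parity, it is the last on the list. Apply a uniformly random permutation to the rest of the list, and let the $i$th comparator join positions $2i-1$ and $2i$. The network is now described by independent permutations, one for each round and score.

The \emph{entries of score $0$} are the inputs. For $1\le j\le L$, the \emph{entries of score $j$} are the minimum outputs of all comparators at score $j-1$, over all rounds. This is a fixed set of places. It has at most $N$ elements, since a wire reaches a given score only once. Everything that happens at scores $j$ and higher is determined by the permutations and by the values at the entries of score $j$.

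Given a $0/1$ input, let $a_j$ be the number of ones at the entries of score $j$. Call a comparator a \emph{collision} if both of its inputs are ones. Then $a_{j+1}$ is the number of collisions at score $j$, and $a_L$ is the number of ones on discarded wires. Comparators conserve ones, so $a_0\ge a_1\ge\dots\ge a_L$.

The next lemma is the heart of the construction.

\begin{lemma}\label{lem:collisions}
With probability at least $1/2$, the following holds for every $0/1$ input and every $0\le j<L$. If $1\le a_j\le N/L^{14}$, then
\[
a_{j+1}+a_{j+2}+\dots+a_L\le\Bigl(1+\frac{4g}{\log(N/a_j)}\Bigr)a_j .
\]
\end{lemma}

\begin{proof}
Fix $j$ and a set $E$ of $a$ entries of score $j$, where $1\le a\le N/L^{14}$. Put ones on $E$ and zeros on the other entries of score $j$, and run the part of the network at scores $j$ and higher. We bound the number of collisions in this run. For an actual input whose ones at the entries of score $j$ form the set $E$, this number is $a_{j+1}+\dots+a_L$.

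Reveal the permutations round by round, and within a round class by class. In a class, repeatedly take a one whose partner is not yet known and reveal its partner. Call this a \emph{trial}, and call it a success if the partner is also a one. When all ones of the class have partners, reveal the rest of its permutation. The successes are exactly the collisions.

At most $a$ ones are present in any round, so there are at most $8La$ trials. A class that plays has at least $P-1$ positions, and fewer than $a$ earlier trials in it have used two positions each. The partner is thus uniform among at least $P-2a\ge P/2$ positions, of which fewer than $a$ hold ones. Each trial therefore succeeds with conditional probability at most $2a/P$. By Lemma~\ref{lem:trials}, for every integer $s\ge a$,
\[
\Pr(\text{at least $s$ collisions})
\le\binom{8La}{s}\Bigl(\frac{2a}{P}\Bigr)^s
\le\Bigl(\frac{24La}{s}\cdot\frac{2aL^5}{N}\Bigr)^s
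\le\Bigl(\frac{L^7a}{N}\Bigr)^s .
\]

Let $x=\log(N/a)$. Then $x\ge2g$, and the last bound equals $2^{-(x-g)s}$. Take $s=\lceil(1+4g/x)a\rceil$. Since
\[
(x-g)\Bigl(1+\frac{4g}{x}\Bigr)=x+3g-\frac{4g^2}{x}\ge x+g,
\]
the probability of at least $s$ collisions is at most $2^{-(x+g)a}$.

There are at most $\binom Na\le(3\cdot2^x)^a$ choices of $E$. So the probability that some $j$ and some $E$ violate the claim is at most
\[
L\sum_{a\ge1}(3\cdot2^{-g})^a=L\sum_{a\ge1}(3/L^7)^a\le1/2 . \qedhere
\]
\end{proof}

From now on we fix permutations with this property. It remains to solve the recurrence. A first, crude solution shows that the ones thin out geometrically. This makes the error terms small enough for a second, sharp solution.

\begin{lemma}\label{lem:filter}
Let $1\le k\le N/L^{14}$. Every input with at most $k$ ones leaves at most $k2^{-\ell}$ ones on the discarded wires.
\end{lemma}

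\begin{proof}
We may assume $a_L\ge1$. Then $1\le a_j\le k$ for all $j$, and Lemma~\ref{lem:collisions} applies at every score below $L$. Put
\[
T_j=a_j+\dots+a_L,\qquad\eta_j=\frac{4g}{\log(N/a_j)}\le2 .
\]
For $j<L$ the lemma states that $T_{j+1}\le(1+\eta_j)(T_j-T_{j+1})$, that is,
\begin{equation}\label{eq:step}
T_{j+1}\le\frac{1+\eta_j}{2+\eta_j}\,T_j\le\min\Bigl(\frac34,\ \frac12\Bigl(1+\frac{\eta_j}{2}\Bigr)\Bigr)T_j .
\end{equation}
It also gives $T_0=a_0+T_1\le4k$.

The first bound in~\eqref{eq:step} yields $a_j\le T_j\le4k(3/4)^j$. Hence
\[
\log(N/a_j)\ge2g-2+0.4j\ge0.4(j+1),
\]
and so $\eta_j\le10g/(j+1)$. The second bound in~\eqref{eq:step} now yields
\[
a_L=T_L\le4k\,2^{-L}\exp\Bigl(\sum_{j=0}^{L-1}\frac{5g}{j+1}\Bigr)
\le4k\,2^{-L}\exp\bigl(5g(1+\ln L)\bigr).
\]
As $g=7\log L$, this is at most $k\,2^{-L+2+35(\log L)(\log L+2)}$. For large $\ell$ we have $L\le2\ell$, and therefore $2+35(\log L)(\log L+2)\le40\log^2\ell\le L-\ell$.
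\end{proof}

Reversing every comparator gives a dual network, in which the roles of zeros and ones are exchanged. We apply the tournament to the low wires and its dual to the high wires.

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Let $\ell=\log(1/\eps)\ge2$. If $\ell<\ell_0$, Corollary~\ref{cor:rough} with $\delta=\eps/4$ gives size $O(n)$ and depth $O(1)$, which suffices. Otherwise define $L$ as above, and let $\delta=L^{-16}$ and $k=\delta n$. We have $k\ge1$, because $n\ge2^\ell\ge L^{16}$.

First run \texttt{ROUGH-SPLIT}$(n,t,\delta)$. It leaves at most $k$ ones on $\Lo$ and at most $k$ zeros on $\Hi$. If $|\Lo|\ge n/L^2=L^{14}k$, run \texttt{SCORED-TOURNAMENT}$(|\Lo|,\ell)$ on $\Lo$; if not, keep all of $\Lo$. Treat $\Hi$ in the same way with the dual network. Let $\Lo'$ and $\Hi'$ be the sets of discarded wires. By Lemma~\ref{lem:filter}, the number $u$ of ones on $\Lo'$ and the number $v$ of zeros on $\Hi'$ are each at most $\delta\eps n$.

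The remaining wires, namely $\Mid$ and the kept wires, form the \emph{window}. By Lemmas~\ref{lem:split} and~\ref{lem:cost}, its size is $n'\le3n/L^2$. Let $t'=t-|\Hi'|$. Since $|\Hi'|\le t$ and $|\Lo'|\le n-t$, we have $0\le t'\le n'$. Apply to the window the network of Corollary~\ref{cor:rough} for $n'$, $t'$ and accuracy $\eps/8$. The top wires of the whole network are its $t'$ top wires together with $\Hi'$.

The window receives $t'-u+v$ ones. With exactly $t'$ ones, at most $\eps n/4$ of them would end on its bottom wires. By Lemma~\ref{lem:basic}, removing ones cannot increase this number, and each additional one increases it by at most $1$. The total error is therefore at most
\[
u+v+\eps n/4\le(2\delta+1/4)\,\eps n<\eps n .
\]

The three stages have sizes $O(n\log L)$, at most $nL$, and $O(n'\ell)=O(n)$. The sum is $n\ell+O(n\log^2\ell)$. Their depths are $O(\log L)$, at most $8L$, and $O(\ell)$.
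\end{proof}

\section{Exact Selection}\label{sec:exact}

With $\eps=1/n$, Theorem~\ref{thm:approx} gives an exact selector of size $n\log n+O(n(\log\log n)^2)$ and depth $O(\log n)$ for every $t$. To prove Theorem~\ref{thm:exact} we have to replace $\log n$ by $\log t$. When $t$ is much smaller than $n$, the ones are sparse from the start, so we can shrink the problem with Phase II alone.

Let $\ell=\log(2t)$. If $\ell<\ell_0$, then $t$ is bounded, and $t$ successive knockout tournaments extract the $t$ largest values with size $O(n)$ and depth $O(\log n)$. Otherwise define $L$ as in Section~\ref{sec:approx} and use Algorithm~\ref{alg:exact}.

\begin{algorithm}[H]
\caption{Exact Selection}\label{alg:exact}
\begin{algorithmic}[1]
\STATE Let $W$ be the set of all $n$ wires.
\WHILE{$|W|\ge L^{14}t$}
  \STATE Run \texttt{SCORED-TOURNAMENT}$(|W|,\ell)$ on $W$, and replace $W$ by the set of kept wires.\label{line:pass}
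\ENDWHILE
\STATE Run on $W$ the selector of Theorem~\ref{thm:approx} for $t$ and $\eps=1/|W|$, and use its top wires.\label{line:finish}
\end{algorithmic}
\end{algorithm}

The cost of the two steps is as follows.

\textbf{Step~\ref{line:pass}:} By Lemma~\ref{lem:cost}, a pass has size at most $|W|L$ and shrinks $W$ by a factor of at least $L^2$. All passes together have size at most
\[
nL(1+L^{-2}+L^{-4}+\cdots)=n\log t+O(n(\log\log t)^2).
\]
There are $O(\log(2n/t))$ passes, each of depth $O(\log t)$.

\textbf{Step~\ref{line:finish}:} Here $|W|<L^{14}t$, so $\log|W|\le\log t+O(\log\log t)$. The step has size at most $|W|\bigl(\log t+O((\log\log t)^2)\bigr)$ and depth $O(\log t)$. If no pass was made, this is the whole network. If a pass was made, then $|W|\le n/L^2$ and the step has size $O(n)$.

\paragraph{Correctness.}
Consider an input with $t$ ones. We claim that all of them lie in $W$ throughout. This is true at the start. In a pass, Lemma~\ref{lem:filter} applies with $k=t$ and shows that at most $t2^{-\ell}=1/2$ ones are discarded, hence none. In particular $|W|\ge t$ at all times. The selector in Step~\ref{line:finish} has error less than $1$, so it moves all $t$ ones to its top wires. This proves Theorem~\ref{thm:exact}. \qed

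\medskip

Another $t-1$ comparators isolate the $t$th largest value, and another $O(t\log t)$ sort the $t$ largest values. For $t\to\infty$ with $t=o(n)$, neither addition changes the leading term.

\section{A Lower Bound}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Identify a $0/1$ input with its set $X$ of ones. Let $Z(X)$ be the number of comparators that receive two zeros on input $X$, and let $Y(X)$ be the number that receive two ones. The first lemma is Alekseev's labelling argument~\cite{Ale69}, started from an arbitrary input in place of the empty one.

\begin{lemma}\label{lem:labels}
Fix a network and an input $X$. The outputs that are zero on $X$ can be given labels $\lambda(w)\ge0$ with sum $Z(X)$ such that each of these outputs $w$ can be made one by adding at most $2^{\lambda(w)}$ elements to $X$.
\end{lemma}

\begin{proof}
We maintain such labels on the wires that carry zeros while the comparators are applied one at a time. Initially all labels are $0$.

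Suppose a comparator receives two zeros, with labels $\lambda\le\lambda'$. Its maximum output can be made one with $2^\lambda$ additions, and gets the label $\lambda$. By monotonicity, its minimum output can be made one with $2^\lambda+2^{\lambda'}\le2^{\lambda'+1}$ additions, and gets the label $\lambda'+1$. The sum of the labels grows by $1$.

Suppose a comparator receives a zero and a one. The one remains a one under additions, so the minimum output can inherit the label of the zero. A comparator that receives two ones involves no labels. In these two cases the sum is unchanged.
\end{proof}

\begin{lemma}\label{lem:twosided}
Let $1\le h\le m\le t\le n/2$ be integers. Suppose that a network of depth at most $d$ with $t$ top wires has error less than $h$ on every input with $t$ ones. Then its size is at least $(n-2h+2)\log(m/h)-md$.
\end{lemma}

\begin{proof}
Fix inputs $X^-\subseteq X^+$ with $|X^-|=t-m$ and $|X^+|=t+m$, and label the outputs for $X^-$ as in Lemma~\ref{lem:labels}.

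Call a bottom output \emph{cheap} if it is one on $X^-$, or if it is zero and $2^{\lambda(w)}\le m/h$. If there were $h$ cheap outputs, at most $m$ additions would make all of them one. Adding further ones up to a total of $t$ would give an input with error at least $h$. So at most $h-1$ bottom outputs are cheap, and
\[
Z(X^-)\ge(n-t-h+1)\log(m/h).
\]
Now exchange the roles of zeros and ones, and of top and bottom wires. The input $X^+$ has $m$ fewer zeros than $n-t$, and the error also counts the zeros on top wires. The same argument gives
\[
Y(X^+)\ge(t-h+1)\log(m/h).
\]

A comparator is counted in both $Z(X^-)$ and $Y(X^+)$ only if the two runs differ on both of its input wires. By Lemma~\ref{lem:basic}, they differ on exactly $2m$ wires before each layer. Thus at most $m$ comparators per layer are counted twice, and the size is at least $Z(X^-)+Y(X^+)-md$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
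Let $\mu=\min(t,n/d)$ and $y=\log(\mu/(4\eps n))$. The bound to be proved is $ny-3n$, so we may assume $y>0$. Put $h=\lceil\eps n\rceil$ and $m=\lfloor\mu\rfloor$. Then $h\le2\eps n<\mu/2\le m$, and so $\log(m/h)\ge y$. Also $h-1\le\eps n$ and $md\le n$. By Lemma~\ref{lem:twosided}, the size is at least $(1-2\eps)ny-n$. Finally, $2\eps y\le2\eps\log(1/\eps)\le2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The upper bounds are Theorems~\ref{thm:exact} and~\ref{thm:approx}. The lower bound in the first part is Alekseev's; it is also the bound on $Z(X^-)$ above with $h=1$ and $m=t$. For the second part, $d=n^{o(1)}$ gives $\log(n/d)=(1-o(1))\log n$, so $\log\min(t,n/d)\ge(1-o(1))\log t$ in Theorem~\ref{thm:lower}. For the third part, the logarithm in that theorem is $(1-o(1))\log(1/\eps)$.
\end{proof}

\appendix

\section{Tools}

\begin{lemma}\label{lem:basic}
Every comparator network has the following properties.
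\begin{enumerate}
\item Replacing the $t$ largest of $n$ distinct inputs by ones and the others by zeros commutes with running the network.
\item The number of ones is the same at all times.
\item If $X\subseteq X'$, then at all times every wire that is one on $X$ is also one on $X'$, and the two runs differ on exactly $|X'|-|X|$ wires.
\end{enumerate}
\end{lemma}

\begin{proof}
Minimum and maximum commute with nondecreasing maps, a comparator permutes its two values, and both of its outputs are nondecreasing functions of its inputs.
\end{proof}

\begin{lemma}[Ajtai, Koml\'os and Szemer\'edi~\cite{AKS83}]\label{lem:aks}
For every $n\ge2$ there is a comparator network of depth $O(\log n)$, and hence of size $O(n\log n)$, that sorts $n$ inputs.
\end{lemma}

\begin{lemma}[Hoeffding~\cite{Hoe63}]\label{lem:hoeffding}
Draw $q$ bits without replacement from a population in which a fraction $p$ are ones. For $\gamma>0$, the probability of drawing at least $(p+\gamma)q$ ones is at most $\exp(-2\gamma^2q)$. The same bound holds for drawing at most $(p-\gamma)q$ ones.
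\end{lemma}

\begin{lemma}\label{lem:trials}
Suppose that at most $R$ trials are made in sequence, and that each succeeds with probability at most $p$ conditioned on everything before it. Then the probability of at least $s$ successes is at most $\binom Rsp^s$.
\end{lemma}

\begin{proof}
Pad the sequence to length $R$ with trials that always fail. Any $s$ given trials all succeed with probability at most $p^s$. Take a union bound over the choices of these trials.
\end{proof}

\end{document}
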